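\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\f}{\mathfrak f}
\newcommand{\g}{\mathfrak g}
\newcommand{\sk}{\mathfrak c}

\begin{document}
\title{Skeleta and Grothendieck groups of Liouville domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lazarev proved that the middle cohomology of a Weinstein domain $X^{2n}$ surjects onto the Grothendieck group of its wrapped Fukaya category. We extend this to every stopped Liouville domain whose skeleton has zero $(n+1)$-dimensional Hausdorff measure. If the domain is not Weinstein, we stabilize it once. The dimension $n+1$ is optimal: for every $n\ge2$ there is a Liouville domain with $(n+1)$-dimensional skeleton, zero middle cohomology, and Grothendieck group of infinite rank. For $n\ge5$ this domain can be a ball.
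\end{abstract}
\maketitle

\section{Introduction}

\subsection{Skeleta and the Grothendieck group}

The backward Liouville flow contracts a Liouville domain $X^{2n}$ toward its skeleton. If $X$ is Weinstein, the skeleton is a union of isotropic cells. In general it can have dimension greater than $n$, or be fractal \cite{Hu}. In this paper we determine how large it can be before the Grothendieck group of the wrapped Fukaya category ceases to be governed by topology.

We do not distinguish a domain from its completion. A \emph{stop} is any closed subset $\f\subset\partial X$. The \emph{skeleton} $\sk$ of $(X,\f)$ consists of the points that do not flow to $\partial X\setminus\f$. Let $\W(X,\f)$ be the category of twisted complexes in the partially wrapped Fukaya category of \cite{GPS2}. As in \cite{La}, we use $\Z/2$-coefficients, grade Lagrangians by orientations, and do not take the split-closure. A Lagrangian $L$ has a class $[L]\in K_0(\W(X,\f))$ and a class $\langle L\rangle$ in
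\[
H^n(X,\f):=H_n(X,\partial X\setminus\f;\Z)\cong H_n(X,X\setminus\sk;\Z).
\]
By duality, this group is the \v Cech cohomology of the pair.

Suppose that $X$ is Weinstein and $\f$ is empty or a Weinstein hypersurface. Lazarev \cite[Theorem 1.4, Proposition 2.15]{La} proved that $\langle L\rangle\mapsto[L]$ defines a surjection $H^n(X,\f)\to K_0(\W(X,\f))$. Bosshard \cite{Bo} later identified its source with the Lagrangian cobordism group, also in the Weinstein setting. Lazarev's proof depends on handles: those of index $n$ give generators \cite{CDGG,GPS2}, and those of index $n-1$ give relations. We show that a bound on the size of the skeleton is enough.

The \emph{stabilization} of $(X,\f)$ is $X\times\C$ with the stop whose skeleton is $\sk\times\R$. It is the stopped form of the product with $T^*D^1$. Its middle cohomology is again $H^n(X,\f)$, and we denote its category by $\W^{st}(X,\f)$. There is a fully faithful functor $\W(X,\f)\to\W^{st}(X,\f)$, which is an equivalence in Lazarev's setting \cite[Theorems 1.5, 1.13]{GPS2}. Write $\Hm^k$ for $k$-dimensional Hausdorff measure.

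\begin{theorem}\label{main}
Let $X^{2n}$ be a Liouville domain with a stop $\f$, and suppose that $\Hm^{n+1}(\sk)=0$.
\begin{enumerate}
\item There is a surjective homomorphism $\mathcal L:H^n(X,\f)\to K_0(\W^{st}(X,\f))$ with $\mathcal L\langle L\rangle=[L]$ for every Lagrangian $L$ in the stabilization.
\item If $X$ is Weinstein and $n\ge2$, the same holds for $\W(X,\f)$ itself.
\end{enumerate}
\end{theorem}

See Section \ref{relations} for the proof. The hypothesis holds whenever the Hausdorff dimension of $\sk$ is less than $n+1$. A Weinstein skeleton has dimension at most $n$, so we recover Lazarev's theorem. We do not know whether the stabilization can be omitted when $X$ is not Weinstein.

The skeleton need not have any smooth points, so there may be no co-cores or linking disks. Instead we study how $[L]$ changes when $\partial L$ crosses the stop. We show that this change is local on $\partial L$. It is therefore defined for families of \emph{immersed} Legendrian disks, and the h-principle for such immersions shows that it is homological.

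\begin{example}
For Weinstein $X$, the hypothesis says that $\Hm^n(\f)=0$. This allows any closed countable union of submanifolds of dimension at most $n-1$, isotropic or not. It also allows the union of the Reeb push-offs of a closed Legendrian over a Cantor set of times of Lebesgue measure zero. Such a stop can have Hausdorff dimension $n$.
\end{example}

By Thomason's theorem \cite{Th}, a split-generating triangulated subcategory that surjects onto $K_0$ is the whole category. So the generation result of \cite{La} extends as well.

\begin{corollary}
In either case of Theorem \ref{main}, Lagrangians that split-generate the category, and whose classes generate $H^n(X,\f)$, generate the category.
\end{corollary}

\subsection{Liouville domains with large Grothendieck group}

One might hope that Theorem \ref{main} holds for all Liouville domains, or at least for those with the topology of a Weinstein domain. In fact it fails as soon as the skeleton reaches dimension $n+1$.

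\begin{theorem}\label{sharp}
For every $n\ge2$ there is a Liouville domain $X^{2n}$ such that
\begin{enumerate}
\item its skeleton is a finite union of submanifolds of dimension at most $n+1$;
\item $H^n(X;\Z)=0$;
\item $K_0(\W(X))$ and $K_0(\W^{st}(X))$ have infinite rank.
\end{enumerate}
For $n\ge5$, one can take $X$ diffeomorphic to $B^{2n}$.
\end{theorem}

See Section \ref{examples} for the proof, and Remark \ref{stopsharp} for the sharpness of Theorem \ref{main}(2). Our domains are built from the torus bundle domains of Geiges, Mitsumatsu and Huang \cite{Ge,Mi,Hu}. The closest earlier result is due to Cieliebak, Lazarev, Massoni and Moreno \cite[Theorem 2]{CLMM}. In dimension four, they showed that no Lagrangian cylinder over a closed Anosov orbit is split-generated by the others. This does not exclude relations in $K_0(\W(X))$, which may involve arbitrary Lagrangians. We separate these cylinders by an invariant of the whole category: Floer cohomology with a non-exact torus, together with the action of the Liouville flow on it.

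Since $\W^{st}(X)$ is invariant under Liouville homotopy, the two theorems determine the least possible dimension of a skeleton.

\begin{corollary}
For $n\ge5$, there is a Liouville homotopy class on $B^{2n}$ in which the minimal Hausdorff dimension of the skeleton is exactly $n+1$.
\end{corollary}

In particular, these balls are not Weinstein. We claim no priority for that consequence; compare \cite{FW}.

\section{Relations in the wrapped category of a thin stop}\label{relations}

In this section we prove Theorem \ref{main}. Let $(W^{2m},\g)$, $m\ge2$, be a stopped Liouville domain, and put $Y=\partial W$. Lagrangians are oriented, exact, properly embedded, and cylindrical at infinity. We call $L$ \emph{admissible} if $\partial L\cap\g=\emptyset$, and we call $\g$ \emph{thin} if $\Hm^m(\g)=0$.

\subsection{Background and general position}

We use the following facts from \cite{GPS2}. They hold for arbitrary stops.
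\begin{enumerate}
\item[(F1)] An isotopy through admissible Lagrangians gives an isomorphism. Shrinking the stop gives a functor.
\item[(F2)] The cohomology of a morphism space is the direct limit of Floer cohomology over a cofinal wrapping. A positive isotopy whose boundary leaves every compact subset of $Y\setminus\g$ is cofinal.
\item[(F3)] Suppose that $L^w$ is obtained by passing $\partial L$ once, transversely and positively, through a smooth Legendrian point of $\g$. Then the cone of the continuation map $L^w\to L$ is the linking disk at that point \cite[Theorem 1.10]{GPS2}. The disk is oriented by the orientation of $\partial L$ near the crossing.
\item[(F4)] A Lagrangian disjoint from the skeleton is a zero object.
\end{enumerate}
Fact (F4) is the case of no intersection points in the proof of \cite[Theorem 1.14]{GPS2}: the stabilization of the Lagrangian can be moved to a zero object without meeting the stop.

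Recall also that $\Hm^k(Z)=0$ if and only if $\Hm^{k+j}(Z\times\R^j)=0$; see \cite[Section 2.10]{Fe}. Let $Q$ be the oriented $(m-1)$-simplex and $I=[0,1]$.

\begin{proposition}\label{generic}
Let $Z\subset Y$ satisfy $\Hm^m(Z)=0$.
\begin{enumerate}
\item The smooth image of a manifold of dimension at most $m-1$ can be moved off $Z$ by a $C^\infty$-small contact isotopy.
\item A family of Legendrian immersions $Q\to Y$ parametrized by $I$ or $I^2$ has a $C^\infty$-small perturbation with no double points on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E:M\times V\to N$ be a submersion with $V\subset\R^d$ open. Suppose that $Z'\subset N$ has $\Hm^k(Z')=0$, where $k+\dim M\le\dim N$. Locally $E^{-1}(Z')$ is a product $Z'\times\R^j$ with $k+j\le d$, so its projection to $V$ has measure zero. Hence $E(M\times v)$ misses $Z'$ for almost every $v$.

For (1), let $V$ parametrize the time-one flows of small elements of a finite-dimensional space of contact vector fields spanning every tangent space.

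For (2), extend the immersions to contact immersions of a neighborhood of the zero section of $J^1Q$. Perturb by the $1$-jets of small polynomials of degree at most three. These jets can be prescribed independently at two distinct points, so evaluation at such pairs is a submersion to $Y\times Y$. Take $Z'$ to be the diagonal copy of $Z$. The required inequality is $m+2(m-1)+2\le4m-2$, which holds since $m\ge2$.
\end{proof}

\subsection{Locality of wrapping}

Fix a Weinstein neighborhood of $\partial L$ in $Y$. For a small function $g$ on $\partial L$, let $L_g$ be obtained by extending the Legendrian isotopy $j^1(tg)$, $t\in I$, to $L$. A \emph{bump} on a disk is a function $h\ge0$, supported in the interior, whose only critical point in $\{h>0\}$ is a nondegenerate maximum.

The next result holds for any stop. Its proof replaces the stop by a Reeb push-off of the Legendrians involved, following the idea of forward stopped inclusions in \cite{GPS2}.

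\begin{proposition}\label{bump}
Let $B=D\times\{|p|,|z|\le\delta\}\subset J^1D$ be a Darboux chart in $Y$, where $D$ is a round disk. Let $L,L'$ be admissible Lagrangians whose boundaries both meet $B$ in the oriented zero section. Let $h$ be a bump on $D$ with $|h|,|dh|<\delta$ and $j^1h\cap\g=\emptyset$. Then in $K_0(\W(W,\g))$,
\[
[L_h]-[L]=[L'_h]-[L'].
\]
\end{proposition}

\begin{proof}
Choose a smaller concentric disk $D_0$ whose interior contains the support of $h$. Perturb $\partial L'\cap B$ to $j^1(-g)$, where $g$ vanishes on $D_0$ and increases radially, without critical points, outside $D_0$. Extend the perturbation generically, so that $\partial L\cap\partial L'=D_0$. If it is small, it changes neither $[L']$ nor $[L'_h]$.

Let $\Sigma$ be the union of the boundaries of $L,L_h,L',L'_h$. Choose a contact form equal to $dz-p\,dq$ on $B$. Away from $D_0$, the set $\Sigma$ is an embedded Legendrian. Inside $B$, its only Reeb chord lies over the maximum of $h$. Hence the lengths of the Reeb chords of $\Sigma$ have a positive lower bound. Choose $\epsilon>0$ below this bound, and so small that $\Sigma$ misses $\g$ while flowing for time $\epsilon$. Let $\mathfrak s$ be the image of $\Sigma$ at time $\epsilon$.

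The Reeb flow for times in $[0,\epsilon)$ wraps each of the four Lagrangians toward $\mathfrak s$ without meeting $\mathfrak s\cup\g$. By (F2), this wrapping is cofinal for both stops $\mathfrak s\cup\g$ and $\mathfrak s$. So the functor
\[
\W(W,\mathfrak s\cup\g)\longrightarrow\W(W,\mathfrak s)
\]
is fully faithful on these four objects, and hence on their twisted complexes.

For small $\epsilon$, the isotopy $j^1(th)$ crosses $\mathfrak s$ exactly once. This happens over the maximum of $h$, at $t=\epsilon/\max h$, on the smooth sheet $\{p=0,z=\epsilon\}$. The crossing is positive and transverse. By (F3), there are morphisms $L_h\to L$ and $L'_h\to L'$ in $\W(W,\mathfrak s)$ whose cones are the same oriented linking disk. By full faithfulness, these morphisms and the isomorphism of their cones lift to $\W(W,\mathfrak s\cup\g)$. Now apply the functor to $\W(W,\g)$.
\end{proof}

From now on $\g$ is thin. This lets us break small isotopies into bumps with admissible intermediate stages.

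\begin{proposition}\label{local}
Let $L,L'$ be Lagrangians, not necessarily admissible. Let $P$ be a compact oriented codimension zero submanifold of both $\partial L$ and $\partial L'$. Fix Weinstein neighborhoods agreeing over $P$, and a compact set $K\subset\operatorname{Int}P$. Let $g,g'$ be functions on $\partial L,\partial L'$ agreeing on $P$, and let $u$ be supported in $K$. If $g,g',u$ are sufficiently $C^2$-small, then
\[
[L_{g+u}]-[L_g]=[L'_{g'+u}]-[L'_{g'}]
\]
whenever these four Lagrangians are admissible.
\end{proposition}

\begin{proof}
Using a fixed partition of unity, write $u=\sum u_i$, where $u_i$ is supported in the unit ball of a chart $\{|q|\le3\}\subset\operatorname{Int}P$. Fix a radial bump $h_0$ supported in $\{|q|\le2\}$ and equal to $2-|q|^2$ on the unit ball. For $a_i$ a fixed large multiple of $\|u_i\|_{C^2}$, the function $a_ih_0+u_i$ is positive and strictly concave on the unit ball. So $u_i=(a_ih_0+u_i)-a_ih_0$ is a difference of small bumps.

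We can therefore add $u$ to $g$ and $g'$ by adding and subtracting finitely many bumps. By Proposition \ref{generic}, a small contact isotopy makes every intermediate stage admissible, without changing the four given classes. Apply Proposition \ref{bump} at each step, translating the chart so that the lower Legendrian is the zero section, and sum.
\end{proof}

\subsection{From isotopies to homology classes}

Let $\mathcal I$ be the space of Legendrian immersions $\iota:Q\to Y$ such that $K_\iota=\iota^{-1}(\g)$ lies in $\operatorname{Int}Q$ and $\iota$ is injective on $K_\iota$. These are $C^\infty$-open conditions. Call $\iota$ admissible if $K_\iota=\emptyset$. Admissible immersions are dense by Proposition \ref{generic}.

A \emph{carrier} of $\iota$ is a Lagrangian $L$ with $\partial L\cap\g=\iota(K_\iota)$, such that $\iota$ embeds a neighborhood of $K_\iota$ in $\partial L$ preserving orientation. We construct carriers by doubling, as in \cite{GPS3}.

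\begin{proposition}
Every $\iota\in\mathcal I$ has a carrier.
\end{proposition}

\begin{proof}
Choose a compact neighborhood $P$ of $K_\iota$ with smooth boundary, and a slight enlargement $P^+$ on which $\iota$ is an embedding. Let $\rho:P^+\to\R$ be positive on $P$ and decrease transversely through zero in the collar $P^+\setminus P$. Choose a nonincreasing function $c(r)$ that exceeds $\max\rho$ for small $r$, vanishes for large $r$, and has $c'<0$ where $0<c\le\max\rho$.

Identify the symplectization of $J^1P^+$ with $T^*(P^+\times\R_{>0})$, so that the cone over $j^1f$ is the graph of $d(rf)$. The graphs of the differentials of
\[
\pm\epsilon\,r\,(\rho(q)-c(r))^{3/2}
\]
over $\{\rho\ge c\}$ join smoothly to form an orientable exact Lagrangian. It is embedded, since the two $r$-derivatives have opposite signs where $\rho>c$. For small $\epsilon$ it lies over a Weinstein neighborhood of $\iota(P^+)$. After translating by a $1$-jet, its upper boundary sheet contains $\iota(P)$, and we orient it accordingly.

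Finally, move the rest of the boundary off $\g$ using Proposition \ref{generic}, cutting off the contact Hamiltonian near $\iota(P)$. The cutoff creates no intersections, because a collar of $\iota(\partial P)$ already misses $\g$.
\end{proof}

Let $L$ be a carrier of $\iota$. Let $\chi$ be a cutoff function on $\partial L$ that equals one near $\iota(K_\iota)$ and is supported in the embedded neighborhood. Over the support of $\chi$, an immersion $\iota'$ close to $\iota$ is the $1$-jet of a small function $g$. If $\iota'$ is admissible, so is $L_{\chi g}$, and we put
\[
\Psi(\iota')=[L_{\chi g}].
\]
We call $\Psi$ a \emph{potential} at $\iota$. It is a locally constant function on the admissible immersions near $\iota$.

The germ of $\Psi$ at $\iota$ does not depend on $\chi$ or on the Weinstein neighborhood. Indeed, two small admissible deformations of $\partial L$ that agree on a fixed neighborhood of $\iota(K_\iota)$ are joined through admissible ones by linear interpolation. By Proposition \ref{local}, changing the carrier changes the germ by a constant. Moreover, $\Psi$ is also a potential at every nearby $\iota'$, since $L_{\chi g}$ is a carrier of $\iota'$.

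Potentials can therefore be continued uniquely along paths in $\mathcal I$, by adjusting constants. For a path $\iota_t$ with admissible endpoints, let $\mu(\iota_t)\in K_0(\W(W,\g))$ be the final value minus the initial value. This element is additive under concatenation. It is invariant under homotopies in $\mathcal I$ during which the endpoints stay admissible.

An isotopy $L_t$ with admissible endpoints has a \emph{trace} in $H_m(Y,Y\setminus\g)$, swept out by $\partial L_t$. We orient it so that its image in $H_m(W,Y\setminus\g)$ is $\langle L_1\rangle-\langle L_0\rangle$, and use the same convention for $Q\times I$.

\begin{proposition}\label{trace}
There is a homomorphism $\mu:H_m(Y,Y\setminus\g)\to K_0(\W(W,\g))$ that takes the trace of every isotopy $L_t$ with admissible endpoints to $[L_1]-[L_0]$.
\end{proposition}

\begin{proof}
Legendrian immersions satisfy the parametric, relative, $C^0$-dense h-principle \cite[Chapter 16]{EM}. The formal datum over a point of $Q$ is a Lagrangian frame of the contact distribution. The space of such frames retracts to the connected group $U(m-1)$.

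Let $a:(Q\times I,\partial(Q\times I))\to(Y,Y\setminus\g)$ be a map. Formal data exist because $Q\times I$ is contractible. By the h-principle and Proposition \ref{generic}(2), $a$ is $C^0$-close to a path $\iota_t$ in $\mathcal I$ with admissible endpoints. Put $\mu(a)=\mu(\iota_t)$.

Suppose that two such paths are homotopic as maps of pairs. Since $U(m-1)$ is connected, their formal data extend over the homotopy. The relative h-principle approximates the homotopy by a two-parameter family of Legendrian immersions, and Proposition \ref{generic}(2) perturbs this family into $\mathcal I$. A small perturbation does not change $\mu$ of the two paths. So $\mu(a)$ depends only on the free homotopy class of $a$.

Additivity under concatenation now shows that $\mu$ is a homomorphism on $\pi_m(Y,Y\setminus\g)$, invariant under $\pi_1(Y\setminus\g)$. By Proposition \ref{generic}(1), the pair $(Y,Y\setminus\g)$ is $(m-1)$-connected. By the relative Hurewicz theorem \cite[Theorem 4.37]{Ha}, applied to each component of $Y$, the map $\mu$ descends to $H_m(Y,Y\setminus\g)$.

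It remains to evaluate $\mu$ on a trace. Triangulate $\partial L_0$. After a small contact isotopy, the trace of the $(m-2)$-skeleton misses $\g$, and $L_t$ is admissible for all rational $t$. The top simplices give paths $\iota^j_t$ in $\mathcal I$, whose classes sum to the trace.

Fix $t_0$. Write the nearby boundaries as $j^1g_t$ over $\partial L_{t_0}$. Choose cutoffs $\chi_j$ supported inside the simplices, whose sum is one near $\partial L_{t_0}\cap\g$. For rational $t$ near $t_0$, the Lagrangian $L_t$ is isomorphic to $(L_{t_0})_{\sum\chi_jg_t}$. We pass between two such times by changing one summand at a time. All these stages are admissible. By Proposition \ref{local}, the $j$th step changes the class by the increment of the potential at $\iota^j_{t_0}$. Summing over a fine rational subdivision of $I$ gives $[L_1]-[L_0]=\sum_j\mu(\iota^j_t)$.
\end{proof}

\subsection{Stabilized Liouville domains}

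Now let $(W,\g)$ be the stabilization of $(X,\f)$, so that $m=n+1$. The set $R=\sk\times[0,\infty)$ is the skeleton for a smaller stop $\g_+\subset\g$. We displace an arbitrary Lagrangian from $\sk\times\R$ by folding $\sk\times\R$ toward $R$.

\begin{proposition}\label{fold}
Every admissible $L\subset W$ is isotopic, with boundary in $Y\setminus\g_+$, to a Lagrangian disjoint from $\sk\times\R$.
\end{proposition}

\begin{proof}
Write points of $X\times\C$ as $(w,u)$ with $u=x+iy$. The set $L\cap(\sk\times\R)$ is compact. A compactly supported cutoff of the Hamiltonian $\pm y$ preserves each line $w\times\R$ and pushes this set into $\{x<0\}$. So we may assume that $L$ and $R$ have disjoint closures in the compactification $\overline W=W\cup Y$.

Fix a small angle $\alpha>0$. Choose a Hamiltonian $H_1$ on $\C$ that vanishes near $[0,\infty)$, is homogeneous of degree two outside a compact set, and whose time-one flow takes the direction $\pi$ at infinity to the direction $\alpha$. Let $\rho:X\to(0,\infty)$ be linear at infinity, and put
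\[
H(w,u)=\epsilon\rho(w)\,H_1\bigl(u/\sqrt{\epsilon\rho(w)}\bigr).
\]
Then $H$ is linear at infinity on $W$. Its flow $\varphi_t$ fixes $R$ and preserves $\rho$. It moves $u$ by the rescaled flow of $H_1$. It moves $w$ along the Hamiltonian flow of $\rho$, at the rate
\[
\partial H/\partial\rho=\epsilon\bigl(H_1-\tfrac12u\cdot\nabla H_1\bigr)\bigl(u/\sqrt{\epsilon\rho}\bigr).
\]
This rate is $O(\epsilon)$, and it vanishes where $H_1$ is homogeneous.

Let $(w,x)\in\sk\times(-\infty,0]$. Then either $\varphi_1(w,x)\in\sk\times e^{i\alpha}[0,\infty)$, or $w$ has moved for time $O(\epsilon)$ and the image satisfies $|u|^2=O(\epsilon)\rho$. Taking first $\alpha$ and then $\epsilon$ small, we place $\varphi_1(\sk\times\R)$ in any given neighborhood of the closure of $R$ in $\overline W$. So $\varphi_t^{-1}(L)$ is the desired isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
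We have $\Hm^{n+2}(\sk\times\R)=0$, so $\g$ is thin. The pair $(\C,\C\setminus[0,\infty))$ has zero homology, so
\[
H_*(W,Y\setminus\g_+)\cong H_*(W,W\setminus R)=0
\]
by the K\"unneth formula. The exact sequence of a triple then gives an isomorphism
\[
j:H_m(Y\setminus\g_+,Y\setminus\g)\longrightarrow H_m(W,Y\setminus\g)\cong H^n(X,\f).
\]
Define $\mathcal L=\mu\circ j^{-1}$.

For admissible $L$, let $b$ be the trace of the isotopy in Proposition \ref{fold}. The final Lagrangian has zero homology class, and it is a zero object by (F4). Hence $j(b)=-\langle L\rangle$ and $\mu(b)=-[L]$, so $\mathcal L\langle L\rangle=[L]$. Since Lagrangians generate $K_0$, the map $\mathcal L$ is surjective.
\end{proof}

\subsection{Weinstein domains with thin stops}

To avoid stabilizing, we make $\f$ $C^0$-close to a Weinstein hypersurface. By Giroux's theorem \cite{Gi}, see also \cite[Section 1]{BHH}, a closed contact manifold has a supporting open book with Weinstein pages. Two opposite pages cut it into two contact handlebodies. Each handlebody can be compressed by a contact isotopy into any neighborhood of the skeleton of its middle page.

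\begin{proof}[Proof of Theorem \ref{main}(2)]
Put $Y=\partial X$; the stop $\f$ is thin. Move the skeleton of the first middle page off $\f$ by Proposition \ref{generic}, and compress the first handlebody toward it. Then $\f$ lies in the second handlebody. After compressing that one, together with $\f$, we may assume that $\f$ lies in a standard neighborhood $N$ of a Weinstein hypersurface $F$.

Lazarev's theorem for $(X,F)$, followed by the functor $\W(X,F)\simeq\W(X,N)\to\W(X,\f)$, gives a homomorphism
\[
\mathcal L':H_n(X,Y\setminus N)\to K_0(\W(X,\f))
\]
with $\mathcal L'\langle L\rangle=[L]$. Since $H_{n-1}(Y,Y\setminus N)\cong H^n(F)=0$, the Mayer--Vietoris sequence reads
\[
H_n(Y,Y\setminus N)\to H_n(X,Y\setminus N)\oplus H_n(Y,Y\setminus\f)\to H_n(X,Y\setminus\f)\to0.
\]
The first group is $H^{n-1}(F)$. It is generated by traces of isotopies $L_t$ that start and end outside $N$ and cross one top cell of the skeleton of $F$. On such a trace, both $\mathcal L'$ and the map $\mu$ of Proposition \ref{trace} give $[L_1]-[L_0]$. So $\mathcal L'$ and $\mu$ together define $\mathcal L$ on $H_n(X,Y\setminus\f)$.

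Every admissible $L$ is the end of an isotopy from some $L_0$ with boundary outside $N$. If $b$ is its trace, then $\mathcal L\langle L\rangle=\mathcal L'\langle L_0\rangle+\mu(b)=[L]$. Surjectivity follows as before.
\end{proof}

\section{Torus bundles and Liouville balls}\label{examples}

In this section we prove Theorem \ref{sharp}. We write $\lambda$ for Liouville forms and $\psi_s$ for Liouville flows.

\subsection{Twisted torus bundles}

Let $A\in GL_d(\Z)$ be hyperbolic with irreducible characteristic polynomial. Assume that it has a real eigenvalue $\kappa>1$ exceeding the moduli of all the others. Let $v$ be a corresponding eigenvector and $E$ the complementary invariant subspace. Put $U=\{rv+e:r>0,\ e\in E\}$.

Let $V^{2k}$ be a Weinstein manifold, possibly a point, with a finite order automorphism $\sigma$ preserving $\lambda_V$. Assume that $V$ contains oriented Lagrangians $S$ and $C$ with $S\cdot C\ne0$, where $S$ is closed, connected, exact and $\pi_1$-injective, and $C$ is properly embedded with $\lambda_V|_C=0$. Set $n=d+k$ and
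\[
M=M(A,V,\sigma)=(T^d\times U\times V)\big/(q,p,y)\sim(A^{-T}q,Ap,\sigma y),
\]
with Liouville form $p\cdot dq+\lambda_V$.

When $V$ is a point, we write $M(A)$. This is a vector bundle over the closed $(d+1)$-manifold $\{e=0\}$, with fiber coordinate $e/r$. The Liouville flow is linear on the fibers, with expanding return map $\kappa A^{-1}|_E$. So $M(A)$ is the completion of a Liouville domain with skeleton $\{e=0\}$. In general, $M$ is a free finite quotient of some $M(A^j)\times V$. Hence it is Liouville, and its skeleton is a finite union of submanifolds of dimension at most $n+1$.

Let $q\in T^d$ be a periodic point of $A^T$ whose least period is even and divisible by the order of $\sigma$. The image $L_q$ of $q\times U\times C$ is an orientable, properly embedded Lagrangian on which $\lambda$ vanishes. For $n=2$ these are the cylinders of \cite{CLMM}. There are infinitely many orbits of such points $q$. Indeed, the number $|\det(A^\ell-1)|$ of points fixed by the $\ell$th iterate is asymptotic to $h^\ell$ for some $h>1$, so every large $\ell$ is a least period.

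\begin{proposition}\label{independent}
Let $X$ be a Liouville manifold containing $M$ as an open subset, with the same Liouville form. Suppose that the $L_q$ are properly embedded in $X$. Then the classes $[L_q]\in K_0(\W(X))$, one for each orbit, are linearly independent. The same holds for their images in $K_0(\W^{st}(X))$.
\end{proposition}

\subsection{The Liouville flow and Floer cohomology}

To prove Proposition \ref{independent}, we use the closed non-exact Lagrangians
\[
P_s=T^d\times v\times\psi_s(S),\qquad P=P_0.
\]
Perturb $S$ to be transverse to every $\sigma^jC$. Let $\Gamma=v\cdot\Z^d$, and put $\theta(q)=v\cdot q\in\R/\Gamma$. By irreducibility, the entries of $v$ are independent over $\mathbb Q$. So $\theta$ is injective on rational points, and in particular on periodic points.

For $\theta\in\R/\Gamma$, let $\K_\theta$ be the space of series $\sum a_it^{\gamma_i}$ with $a_i\in\Z/2$, $\gamma_i\in\theta$, and $\gamma_i\to\infty$. Then $\K=\K_0$ is a field, and each $\K_\theta$ is a line over it.

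Let $N>0$ be even and divisible by the order of $\sigma$. Put $\beta=\kappa^N$ and $\tau=\log\beta$. Then $\psi_\tau(P)=P_\tau$ as oriented Lagrangians. On the torus factor, $\psi_\tau$ acts by $(A^T)^N$, so it multiplies $v\cdot dq$ by $\beta$. Let $\phi$ be the substitution $t^\gamma\mapsto t^{\beta\gamma}$. It is an automorphism of $\K$, and it maps $\K_\theta$ to $\K_{\beta\theta}$.

\begin{proposition}\label{module}
Floer cohomology with $P$ defines a cohomological functor on $H^0\W(X)$ with values in finite-dimensional $\K$-vector spaces. It has a natural $\phi$-semilinear endomorphism $\Phi$ of degree zero, which commutes with the connecting maps and is bijective on Lagrangians.
\end{proposition}

\begin{proof}
By \cite[Section 3.5]{GPS1}, the wrapped category is the localization of a directed $A_\infty$-category $\mathcal O$ at the continuation elements. The operations of $\mathcal O$ count holomorphic polygons. We may assume that its objects are transverse to $P$ and include the $L_q$.

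We first exclude disk bubbles. Choose a Liouville domain $M_0\subset M$ such that the interior of $\psi_{-\tau}(M_0)$ contains $P_s$ for $0\le s\le\tau$. Over boundary arcs labelled by $P_s$, and over strips without extra punctures, use almost complex structures of contact type along $\partial M_0$. By the integrated maximum principle \cite[Lemma 7.2]{AS}, a holomorphic disk with boundary on $P_s$ stays in $M_0$. Since $P_s$ is $\pi_1$-injective in $M$, the boundary is contractible in $P_s$. So the disk has zero area and is constant.

Now define an $\mathcal O$-module by
\[
\mathcal M(L)=\bigoplus_{x\in L\cap P}\K_{\theta(x)},
\]
where $\theta(x)$ uses the torus coordinate of $x$. Weight each polygon by $t^{\int v\cdot dq}$, with the integral taken along its boundary arc on $P$. We choose the variance of the module so that this arc runs from input to output. The other boundary conditions are exact, and so is $S$. Hence, for a fixed tuple of Lagrangians, Stokes' theorem gives
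\begin{equation}\label{energy}
\operatorname{Area}=\int v\cdot dq+O(1).
\end{equation}
Curves of bounded area stay in a compact set by monotonicity, as in \cite{GPS1}. By Gromov compactness, the weighted counts converge and satisfy the module equations.

Since $P$ is compact, wrapping never meets it at infinity. So multiplication by a continuation element is the isomorphism given by isotopy invariance of $HF(L,P)$. This is proved for exact $P$ in \cite[Section 3.3]{GPS1}. Exactness enters there only through the energy bound and the absence of disk bubbles, and we have both. Thus $H^*\mathcal M$ vanishes on the cones of continuation elements and descends to $H^0\W(X)$.

Next we construct $\Phi$. For the data defining $\mathcal M$, impose the contact type condition along $\psi_{-\tau}(\partial M_0)$ as well. Transporting all data by $\psi_\tau$ gives a module $\mathcal M'$, with $\mathcal M'(L)$ generated by $\psi_\tau(L)\cap P_\tau$. The map that acts by $\psi_\tau$ on generators and by $\phi$ on coefficients is a strict semilinear isomorphism $\mathcal M\to\mathcal M'$.

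We compose it with a $\K$-linear continuation morphism $\mathcal M'\to\mathcal M$. This counts strips with $j\ge0$ punctures on one side, not modulo translation, with the same weights. On each side choose a monotone function $s$ that equals $\tau$ near the input, equals $0$ near the output, and is constant near each puncture. The boundary conditions are $P_s$ on the unpunctured side and $\psi_s(L_i)$ on the segments of the other side. They move only in a compact set, because the $L_i$ are cylindrical.

We choose these functions and generic almost complex structures by induction on $j$, compatibly with the following degenerations. When punctures collide, $s$ is constant on the bubble, which carries the data of $\mathcal O$ transported by $\psi_s$. When a strip breaks off at the input or output, it carries the data of $\mathcal M'$ or $\mathcal M$. These degenerations give exactly the terms in the equation for a closed module morphism.

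For compactness, we check that \eqref{energy} still holds. Let $l$ be a path in an exact Lagrangian with primitive $f$. Since $\lambda$ vanishes on the Liouville field, it restricts to $e^s\,d(f\circ l)$ along the path $\psi_s(l)$. Integration by parts bounds the integral of this form by $3\beta\sup|f|$. This applies to each $L_i$ and to the factor $S$, and proves \eqref{energy}.

The composite is a closed semilinear endomorphism $\Phi$ of $\mathcal M$. It therefore acts naturally on the values of $H^*\mathcal M$ at twisted complexes, and on their long exact sequences. On a single Lagrangian, the reversed isotopy gives a homotopy inverse to the continuation map, so $\Phi$ is bijective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{independent}]
Suppose that $\sum a_i[L_{q_i}]=0$, where the $q_i$ lie in distinct orbits $O_i$. Take $N$ divisible by all their periods.

Since $\lambda$ vanishes on $L_{q_i}$, the integrated maximum principle confines to $M_0$ all strips that define the differential or $\Phi$ on $\mathcal M(L_{q_i})$. Lift such a strip to the cover $\R^d\times U\times V$. The $\R^d$-coordinate is constant on each component of the preimage of $L_{q_i}$. So the other side of the strip projects to a contractible loop in $T^d$, and the strip has weight one. It follows that
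\[
H^*\mathcal M(L_{q_i})=\bigoplus_{q\in O_i}\K_{\theta(q)}\otimes_{\Z/2}G_q,\qquad \Phi=\bigoplus_{q\in O_i}\phi\otimes b_q.
\]
Here $G_q$ is a finite-dimensional graded vector space over $\Z/2$, and $b_q$ is an automorphism of it. Counting generators with signs gives $\chi(G_{q_i})=\pm S\cdot C\ne0$. Each $b_q$ has finite order. After replacing $\Phi,\phi,\beta$ by a common power, we may assume that every $b_q$ is the identity.

Finite-dimensional $\K$-vector spaces with a $\phi$-semilinear endomorphism form an abelian category in which every object has finite length. Its Grothendieck group is free on the simple objects. By Proposition \ref{module}, the Euler characteristic $[H^0\mathcal M]-[H^1\mathcal M]$ maps $K_0(\W(X))$ to this group. Therefore
\[
\sum_i a_i\sum_{q\in O_i}\chi(G_q)\,[\K_{\theta(q)},\phi]=0.
\]
The objects in this sum are one-dimensional, hence simple. An isomorphism $(\K_\theta,\phi)\to(\K_{\theta'},\phi)$ is multiplication by a nonzero series in $\K_{\theta'-\theta}$ that is fixed by $\phi$. Its lowest exponent $\gamma$ satisfies $\beta\gamma=\gamma$, so $\gamma=0$ and $\theta=\theta'$. The objects are thus pairwise non-isomorphic, and every $a_i$ is zero.

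For the last claim, the inclusion of sectors $X\times T^*D^1\subset X\times T^*S^1$ gives a functor $\W^{st}(X)\to\W(X\times T^*S^1)$. It takes the stabilization of $L_q$ to $L_q\times T^*_0S^1$. Apply the first claim to
\[
M(A,V\times T^*S^1,\sigma\times\mathrm{id})\subset X\times T^*S^1,
\]
with $S\times S^1$ and $C\times T^*_0S^1$ in place of $S$ and $C$.
\end{proof}

\subsection{Domains with vanishing cohomology}

\begin{proof}[Proof of Theorem \ref{sharp}]
For $n=2,3,4$, take $X=M(A)$, where $A$ is the companion matrix of
\[
x^2-x-1,\qquad x^3-2x^2-x+1,\qquad x^4-x-1
\]
respectively. These polynomials are irreducible. The approximate moduli of their roots are $(1.62,0.62)$, $(2.25,0.80,0.55)$ and $(1.22,1.06,1.06,0.72)$, and the largest root is positive. In each case $\det A=-1$ and $\det(A+1)=\pm1$.

The manifold $X$ retracts to a $T^n$-bundle over the circle. Its monodromy is $-1$ on $H^n(T^n)$ and, up to inverse and transpose, $-A$ on $H^{n-1}(T^n)$. The Wang sequence gives $H^n(X;\Z)=0$. Proposition \ref{independent} gives the infinite rank.

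Now let $n\ge5$ and $k=n-3$. Let $A$ be the companion matrix of the irreducible polynomial $p(x)=x^3-2x^2+x-1$. Its roots are $\kappa\approx1.75$ and a complex pair of modulus $\kappa^{-1/2}$. We have $\det A=1$ and $p(1)=-1$, as for the matrices of Cappell and Shaneson \cite{CS}. Also $p(\zeta)=-\zeta$ for a primitive sixth root of unity $\zeta$. Put
\[
V=\{z_0^3+z_1^2+\dots+z_k^2=1\},\qquad \sigma(z)=(e^{2\pi i/3}z_0,-z_1,z_2,\dots,z_k).
\]
Perturb $|z|^2$ on a compact set to a plurisubharmonic Morse function invariant under $\sigma$ and complex conjugation \cite{Wa}, and give $V$ the resulting Weinstein structure. Conjugation reverses $\lambda_V$, so $\lambda_V$ vanishes on the real locus $C\cong\R^k$. The matching sphere over the segment from $z_0=1$ to $z_0=e^{2\pi i/3}$ meets $C$ transversely at the single point $(1,0,\dots,0)$. By Moser's argument it gives an exact Lagrangian sphere $S$ with $S\cdot C=\pm1$.

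We compute the homology of $M=M(A,V,\sigma)$. The manifold $V$ retracts equivariantly to the join of three points with $k$ copies of $S^0$ \cite[Section 9]{Mil}. So $V\simeq S^k\vee S^k$, and $\sigma$ has eigenvalues $\zeta,\bar\zeta$ on $H_k(V)$. Up to homotopy, $M$ fibers over the circle with fiber $T^3\times V$. Up to sign, the monodromy minus the identity has the following determinants:
\[
\begin{array}{c|cc}
 & j=0,3 & j=1,2\\ \hline
H_j(T^3)\otimes H_0(V) & 0 & |p(1)|=1\\
H_j(T^3)\otimes H_k(V) & |1-\zeta|^2=1 & |p(\zeta)|^2=1
\end{array}
\]
Hence $M$ has the homology of $S^1\times S^3$. This homology is carried by the copy of $M(A)$ over the fixed point $(0,0,1,0,\dots,0)$ of $\sigma$. There $TM$ is pulled back from the circle, so $c_2(M)=0$.

We kill this homology with Weinstein handles. The skeleton has codimension $n-1\ge4$, so $\pi_1(\partial M)=\pi_1(M)=\Z^3\rtimes\Z$. Since $A-1$ is invertible over $\Z$, this group is normally generated by the generator of $\Z$. Attach a $2$-handle along that loop, and call the result $M_1$. Both $M_1$ and its boundary are simply connected. By the Hurewicz theorem, $M_1\simeq S^3\vee S^4$.

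By duality, $(M_1,\partial M_1)$ is $(2n-5)$-connected, so both spheres can be represented in $\partial M_1$. The bundle $TM_1$ is trivial, because $\pi_3BU(n)=0$ and $c_2$ detects $\pi_4BU(n)$. By the h-principle for isotropic immersions and general position \cite[Chapter 7]{CE}, we can represent the two classes by disjoint embedded isotropic spheres with trivial symplectic normal bundles. Attach handles of index $4$ and $5$ along them, which is possible since $n\ge5$. The resulting domain $X$ is contractible with simply connected boundary. By the h-cobordism theorem, it is diffeomorphic to $B^{2n}$.

The skeleton of $X$ is that of $M$ together with the stable manifolds of the three handles, which have dimension at most $n$. By Proposition \ref{generic}(1), we can perturb the gluing along $\partial M$ so that these stable manifolds miss the countably many Legendrians $\partial L_q$. The Liouville flow then embeds the completion of $M$ in that of $X$, and every $L_q$ remains properly embedded. Proposition \ref{independent} completes the proof.
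\end{proof}

\begin{remark}\label{stopsharp}
Theorem \ref{main}(2) is also sharp for $n\ge3$. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Breen and Christian \cite{BC} proved that $M(A)\times\C$ is Liouville homotopic to a Weinstein manifold. So the stabilization of $M(A,T^*T^{n-3},\mathrm{id})$ is, up to homotopy, a $2n$-dimensional Weinstein domain whose stop is a closed $n$-manifold. Its cohomology is finitely generated, but its Grothendieck group has infinite rank by Proposition \ref{independent}.
\end{remark}

\end{document}
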